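# CENTRAL CHARGE OF THE VERTEX MODELS OF PERFECT REPRESENTATIONS

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Perfect crystals [KMN] link solvable vertex models with affine Lie algebras: the paths in a perfect crystal of level $l$ describe the integrable modules of level $l$. Yamane [Y] found such crystals for $U_q(G_2^{(1)})$ by fusing the R-matrix of the 15-dimensional module. For a simple Lie algebra $\mathfrak g$, the perfect representations of level $l$ proposed in [HKOTY] are the Kirillov–Reshetikhin (KR) modules of highest weight $(l/d_r)\Lambda_r$. Here $r$ is any node and $d_r=(\alpha_r,\alpha_r)/2$, with $d_r=1$ for long roots.

At $q=1$ these models are expected to be lattice versions of the Wess–Zumino–Witten theory of the same level, whose central charge is
$$c=\frac{l\dim\mathfrak g}{l+h^\vee}.$$
The central charge of a lattice model is read from the $1/L$ correction to the largest eigenvalue of its transfer matrix on $L$ sites [A, BCN]. The value above comes from Bethe ansatz and T-system calculations [dV, BR, KP, Ku]; see [KNS] for a survey. Those calculations assume a pattern of Bethe roots, or a strip in which the largest eigenvalue has no zeros. Proofs are available for the six-vertex model and the XXZ chain; see [Ko, FGK, DKLM] and their references. Hilfiker and Runkel [HR] proved existence and uniqueness for a class of Y-systems, without relating the solution to a transfer matrix.

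In this paper we prove the predicted correction for every $\mathfrak g$, every node and every level. The modules may be reducible over $\mathfrak g$, as they all are for $G_2$, $F_4$ and $E_8$. We use neither Bethe equations nor explicit R-matrices. The argument has four steps.

1. We show that all KR modules of the Yangian have polarizations, and normalize the R-matrix so that it is holomorphic in the physical strip and unitary on its edge (§4).
2. We write the transfer matrices as completely positive maps. A deformation argument shows that their common Perron–Frobenius eigenvalue has no zeros in the required strips (§5.1).
3. A maximum principle controls the resulting equations as $L\to\infty$. This makes the dilogarithm calculation of Klümper and Pearce [KP] rigorous (§5.2–5.4).
4. We deduce the corresponding formula for the lowest eigenvalue of the spin chain (§6).

Our results concern the central charge. We do not prove convergence of correlation functions.

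## 2 Results

Let $I$ be the set of nodes of $\mathfrak g$, and let $a\mapsto a^*$ be the involution $-w_0$. Put $\kappa=h^\vee/2$ and $\lambda=\pi/\kappa$. For $j=(a,x)$ with $x\in d_a\mathbf Z_{\ge0}$, let $W_j=W^a_x$ be the KR module of the Yangian with highest weight $(x/d_a)\Lambda_a$. We call $x$ its *length*. Fix $r\in I$ and an integer $l\ge1$, and put $V=W^r_l$, $V^*=W^{r^*}_l$.

Let $G(k)$ be the inverse of the matrix $B(k)_{ab}=\sinh(k(\alpha_a,\alpha_b)/2)$. Define
$$z_j(k)=G_{ar}(k)\,e^{-k\max(x,l)/2}\sinh\frac{k\min(x,l)}2,\qquad
\varphi_j(u)=\exp\Big(-2\int_0^\infty z_j(k)\sinh(ku)\frac{dk}k\Big).$$
Put $\mathsf R_j(u)=\varphi_j(u)R_{W_j,V}(u)$, where $R$ is the rational R-matrix fixing the product of highest weight vectors. A star on any of these symbols means that $r$ is replaced by $r^*$.

**Proposition 2.1** *Every $W_j$ has a polarization. Put $\delta_a=(d_a+d_r)/2$. Then $\mathsf R_j$ continues holomorphically to $-\delta_a<\operatorname{Re}u<\kappa+\delta_a$, and*
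$$\mathsf R_j(u)^\dagger=\mathsf R_j(-\bar u)^{-1},\qquad
\big(\mathsf R_j(u-\kappa)^{-1}\big)^{t_V}=\pm\mathsf R_j^*(u).\tag{2.1}$$

Let $L=2n$ and $\mathsf R=\mathsf R_{(r,l)}$. The transfer matrix on $V^{\otimes n}\otimes V^{*\otimes n}$ is
$$T(u)=\operatorname{tr}_0\ \mathsf R_{01}(u)\cdots\mathsf R_{0n}(u)\,\mathsf R^*_{0,n+1}(u)\cdots\mathsf R^*_{0L}(u).$$
If $r^*=r$, this is the homogeneous periodic model. The isotropic point is $u=\kappa/2$, and the scalars $\varphi$ remove the bulk free energy.

**Theorem 2.2** *For all $\mathfrak g,r,l$, the spectral radius of $T(\kappa/2)$ is*
$$\exp\Big(\frac{\pi c}{6L}+o(L^{-1})\Big),\qquad c=\frac{l\dim\mathfrak g}{l+h^\vee}.$$

**Theorem 2.3** *Suppose $r^*=r$ and $|I|\ge2$. The lowest eigenvalue of the nearest-neighbour Hamiltonian $H=-T(0)^{-1}T'(0)$ is*
$$E_L=-\frac{2\pi}{h^\vee}\cdot\frac{\pi c}{6L}+o(L^{-1}).$$

For the Yangian versions of Yamane's modules, $V\cong\bigoplus_{p=0}^lV(p\Lambda_1)$ over $G_2$, both theorems apply with $c=14l/(l+4)$.

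## 3 Preliminaries

### 3.1 Modules over the Yangian

All modules are finite dimensional. We take $\hbar=1$, write $x^\pm_a(z),\xi_a(z)$ for the Drinfeld currents, and write $U(u)$ for the shift of $U$ by $z\mapsto z-u$. On the highest weight vector of $W^a_x$ we have $\xi_a(z)=(z+x/2)/(z-x/2)$ and $\xi_b(z)=1$ for $b\ne a$. The $a$-component of the $\ell$-root $A_{b,\zeta}$ is
$$\frac{z-\zeta+(\alpha_a,\alpha_b)/2}{z-\zeta-(\alpha_a,\alpha_b)/2}.$$
We recall the following facts.

**(Y1)** [D, CP, GNW] The Yangian is generated by $X$ and $J(X)$ for $X\in\mathfrak g$, and the shift sends $J(X)$ to $J(X)+uX$. In the normalization of [GNW], $J(h)$ acts on the highest weight vector of every $W_j$ as $\kappa h/2$. We subtract $\kappa X/2$ from $J(X)$.

The map $\iota:X\mapsto X,\ J(X)\mapsto-J(X)$ is an automorphism reversing the coproduct. The adjoint for the compact form of $\mathfrak g$ extends, by $J(X)^\dagger=-J(X^\dagger)$, to an antilinear anti-automorphism preserving the coproduct. A *polarization* is a positive definite Hermitian form invariant for $\dagger$.

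A simple module of highest weight $m\Lambda_a$ in which $m\Lambda_a-\alpha_a$ has multiplicity one is a shifted KR module, and $J(h)$ detects the shift. Hence $\iota^*W_j\cong W_j$, and the conjugate dual of $W_j(u)$ is $W_j(-\bar u)$. In particular $W_j$ has a nondegenerate invariant Hermitian form. We take it positive on the highest weight vector.

**(Y2)** [HZ, §2] We use the coproduct opposite to that of [HZ]. Modulo terms whose first factor raises the weight, it is
$$x_b^-(z)\mapsto x_b^-(z)\otimes1+\xi_b(z)\otimes x_b^-(z),\qquad x^+_b(z)\mapsto1\otimes x^+_b(z).$$

**(Y3)** [GW, HZ] Let $U$ be simple, with highest and lowest weight vectors $v,v_-$. Write the ratio of their $\ell$-weights as $\prod A_{b,\zeta}$, and let $\mathsf Q_a(z)=\prod(z-\zeta)$, taken over the factors with $b=a$. There is a polynomial Baxter operator on $U$ which fixes $v$ and multiplies $v_-$ by $\mathsf Q_a(z)$. It commutes with $x^-_{b,p}$ for $b\neq a$, and moving it to the right past $x^-_{a,p}$ replaces that generator by $zx^-_{a,p}-x^-_{a,p+1}$.

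The lowest $\ell$-weight of $W^b_y$ is the inverse of the highest $\ell$-weight of $W^{b^*}_y(\kappa)$. Tensor powers of a KR module are simple.

**(Y4)** [D, CP, GTW] For simple $U,U'$, let $\check R(u)=PR_{U,U'}(u)$ be the intertwiner $U(u)\otimes U'\to U'\otimes U(u)$, normalized on highest weight vectors, where $P$ is the flip. It is rational and unique, and $R(\infty)=1$. Up to a scalar it is the image of the universal R-matrix, and it has these properties.

- The matrix entries of $R_{V,U}(u)$ with respect to $V$ generate the image of the Yangian in $\operatorname{End}U$.
- For KR modules, the transpose of $R(u)^{-1}$ in either factor is a multiple of $R(u+\kappa)$, with the node of that factor starred. The multiple is the same for both factors.
- Let $U$ be a composition factor of $U_1\otimes U_2$ whose highest $\ell$-weight is that of $U_1\otimes U_2$ times $\prod A_{b,\zeta}^{-1}$. Then $R_{U_1,V}(u)R_{U_2,V}(u)$ induces $\prod\xi_b^V(u+\zeta)\cdot R_{U,V}(u)$, where $\xi^V$ is the highest $\ell$-weight of $V$.

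By uniqueness, $R(u)^\dagger=R(-\bar u)^{-1}$ for KR modules with their invariant forms.

### 3.2 T-system

Put $j^\pm=(a,x\pm d_a)$. Let $S_j$ be the tensor product of the following modules over the neighbours $b$ of $a$. If $d_b\le d_a$, take $W^b_x$. If $d_a=1/t<d_b=1$, write $x=m+p/t$ with $m\in\mathbf Z$ and $0\le p<t$, and take
$$\bigotimes_{\gamma\in C_{t-p}}W^b_m(\gamma)\otimes\bigotimes_{\gamma\in C_p}W^b_{m+1}(\gamma),\qquad C_p=\Big\{\frac{p+1-2q}{2t}:1\le q\le p\Big\}.$$
Every shift of a factor at node $b$ satisfies $|\gamma|<d_b/2$.

**(Y5)** ([Nj, H], transferred to Yangians by [GT].) The composition factors of $W_j(-d_a/2)\otimes W_j(d_a/2)$ are the two simple modules $W_{j^-}\otimes W_{j^+}$ and $S_j$. Their highest $\ell$-weights differ by $\prod A_{a,\zeta}$, over $x/d_a$ points $\zeta$ of spacing $d_a$ centred at $0$.

A subscript $S_j$ denotes the product over the factors of $S_j$, with shifted arguments. For logarithmic quantities it denotes the sum. Thus $Q_j=\dim W_j$ satisfies $Q_j^2=Q_{j^-}Q_{j^+}+Q_{S_j}$.

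On vectors indexed by the $j$ of positive length, extended by zero at length $0$, define
$$(\Delta z)_j=2\cosh\tfrac{kd_a}2\,z_j-z_{j^-}-z_{j^+},\qquad
(Mz)_j=2\cosh\tfrac{kd_a}2\,z_j-\sum_{W_{j'}(\gamma)\text{ in }S_j}\cosh(k\gamma)z_{j'}.$$

**Lemma 3.1** *(i) At each integer length, $M$ acts by the matrix $B_{ab}/\sinh(kd_a/2)$.*

*(ii) Suppose $z_{(b,x)}=v_b\psi(x)$, where $\psi(0)=0$ and $\psi$ is a combination of $e^{\pm kx/2}$ on each interval $[m,m+1]$. Then $(Mz)_j=(Bv)_a\psi(x)/\sinh(kd_a/2)$.*

*(iii) The matrix ${}^t\!\Delta\, M$ is symmetric.*

**Proof** Only the blocks joining a short node $a$ to a long node $b$ need checking. Put $[p]=\sinh(pk/2t)/\sinh(k/2t)$. The $(a,b)$ block of $-M$ sends $z$ to $[t-p]z_m+[p]z_{m+1}$ at $x=m+p/t$. For $z=\psi$ this equals $[t]\psi(x)$, which gives (i) and (ii).

Applying $\Delta$ to this expression gives $0$ at fractional lengths and $2\cosh(k/2)z_m-z_{m-1}-z_{m+1}$ at length $m$. This is the transpose of the $(b,a)$ block of $-{}^t\!\Delta M$. $\Box$

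### 3.3 Growth of the dimensions

**Lemma 3.2** *The weight multiplicities of $W^a_x$ at a fixed distance from the highest weight are bounded in $x$. Moreover, as $x\to\infty$,*
$$\log Q^a_x=O(\log x),\qquad 0\le\log(Q^a_x/Q^a_{x-l})=O(x^{-1}\log x),\qquad Q_{S_j}/Q_j^2\to0 .$$

**Proof** The highest weight vector $w$ satisfies $x^-_{b,p}w\in\mathbf Cx^-_{b,0}w$. In the associated graded $\mathfrak n^-[z]$-module it is therefore killed by $f_\alpha z^p$ for $p\ge\operatorname{ht}\alpha$. By the PBW theorem, the module is spanned by monomials in a fixed finite set of root vectors. This gives bounded multiplicities and polynomial growth.

By the Q-system, $\log Q^a_x$ is concave in $x$. It is nonnegative and vanishes at $0$, so its increments are nonnegative and $O(x^{-1}\log x)$. The remaining claims follow. $\Box$

### 3.4 Dilogarithm identity

Let $\mathcal L$ be the Rogers dilogarithm, so that $\mathcal L(p)+\mathcal L(1-p)=\mathcal L(1)=\pi^2/6$. Suppose positive numbers $\tilde Q_j$ equal $1$ at lengths $0$ and $l$, and satisfy the Q-system at lengths $0<x<l$. Then $\tilde Q_{S_j}/\tilde Q_{j^-}\tilde Q_{j^+}$ solves the constant Y-system of level $l$, and by [Nk, IIKKN]
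$$\sum_{a,\ 0<x<l}\mathcal L(\tilde Q_{S_j}/\tilde Q_j^2)=\frac{\pi^2}6(c-|I|).\tag{3.1}$$

## 4 Polarization and R-matrix

### 4.1 Poles of the R-matrix

The *symbol* of a polynomial is $\sum e^{-k\zeta}$, summed over its roots. Comparing the highest and lowest $\ell$-weights in (Y3) shows that $B(k)$ is invertible for real $k\neq0$. It also shows that for $U=W^b_y$ the symbol of $\mathsf Q_a$ is
$$\sinh(ky/2)\,\Gamma_{ab}(k),\qquad\Gamma_{ab}=G_{ab}+e^{-k\kappa}G_{ab^*}=\Gamma_{ba}.\tag{4.1}$$
As $k\to+\infty$, the matrix $e^{-k(d_a+d_b)/2}B_{ab}$ tends to $\delta_{ab}/2$. Hence
$$G_{ab}(k)=O(e^{-k(d_a+d_b)/2}).\tag{4.2}$$

**Lemma 4.1** *Let $W=W^a_x$ and $U=W^b_y$. There is a monic polynomial $D$ with symbol*
$$e^{-k\max(x,y)/2}\sinh(k\min(x,y)/2)\,\Gamma_{ab}$$
*such that $D(u)R_{W,U}(u)$ is polynomial. Its roots are real and at least $(d_a+d_b)/2$. The diagonal entry of $R_{W,U}(u)$ at $w\otimes v_-$ is $\pm D^*(\kappa-u)/D(u)$, where $D^*$ is defined with $b^*$ in place of $b$.*

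**Proof** Twisting by $\iota$ shows that $R_{W,U}$ and $R_{U,W}$ have the same denominator. For the assertion on poles we may thus assume $x\ge y$.

Write $v_-=\Xi v$, with $\Xi$ a polynomial in the lowering generators. Obtain $\Xi_z$ from it by substituting $zx^-_{a,p}-x^-_{a,p+1}$ for $x^-_{a,p}$. In $W(u)$, the only pole of $x_a^-(z)w$ and of $\xi_a(z)w$ is $u+x/2$. So (Y2) and (Y3) give
$$\Xi_{u+x/2}(w\otimes v)=w\otimes\Xi_{u-x/2}v=\mathsf Q_a(u-x/2)\,w\otimes v_- .$$
By (Y2), $w\otimes v_-$ generates $w\otimes U$, and hence $W(u)\otimes U$, for every $u$. Therefore $\mathsf Q_a(u-x/2)\check R(u)$ has no poles. Take $D(u)=\mathsf Q_a(u-x/2)$ and use (4.1) and (4.2).

For any $x,y$, the coefficient of $v_-\otimes w$ in $\Xi_{u+x/2}(v\otimes w)$ is $\mathsf Q_a(u+x/2)$. So the diagonal entry is $\mathsf Q_a(u+x/2)/\mathsf Q_a(u-x/2)$. Comparing symbols, with $e^{-k\kappa}\Gamma_{ab^*}(-k)=-\Gamma_{ab}(k)$, gives the stated form. $\Box$

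### 4.2 Construction of the polarization

We combine signature characters [V] with a uniqueness argument for the Q-system, in the spirit of [HKOTY]. Let $\chi_j$ be the signature character of $W_j$, divided by the exponential of its highest weight. We show that
$$\chi_j^2=\chi_{j^-}\chi_{j^+}+e^{-(x/d_a)\alpha_a}\chi_{S_j}.\tag{4.3}$$

For real $\gamma$ with $|2\gamma|<d_a$, the form $(\check R(2\gamma)\,\cdot,\cdot)$ on $W_j(\gamma)\otimes W_j(-\gamma)$ is invariant and Hermitian. By Lemma 4.1 it is nondegenerate. Its signature character is thus $\chi_j^2$, as at $\gamma=0$. Applying this to the pairs of opposite shifts in $S_j$, we see that $S_j$ has signature character $\chi_{S_j}$.

Let $\gamma\to-d_a/2$. The form stays regular, and the layers of its Jantzen filtration carry nondegenerate invariant forms. By (Y5), equation (4.3) holds up to a sign in front of each term on the right. All the forms are positive on the weights obtained from the highest one by subtracting multiples of $\alpha_a$, because $W_j$ is a single $\mathfrak{sl}_2$-string there. Comparing the coefficients of $1$ and $e^{-(x/d_a)\alpha_a}$ shows that both signs are $+$.

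The normalized ordinary characters also satisfy (4.3). Suppose they agree with the $\chi_j$ at all heights below that of $\beta$. The differences $\epsilon_j$ of the coefficients of $e^{-\beta}$ then satisfy $2\epsilon_j=\epsilon_{j^-}+\epsilon_{j^+}$. They vanish at length $0$ and are bounded by Lemma 3.2, so they are zero. By induction the signature character is the character. Thus the form is a polarization.

### 4.3 Normalization of the R-matrix

We finish the proof of Proposition 2.1. For $U=V$ the symbol of $D$ is $z_j+e^{-k\kappa}z_j^*$. Since
$$\frac{\zeta-u}{\zeta+u}=\exp\Big(-2\int_0^\infty e^{-k\zeta}\sinh(ku)\frac{dk}k\Big),\tag{4.4}$$
we have
$$\varphi_j(u)=\frac{D(u)}{D(-u)}\exp\Big(2\int_0^\infty e^{-k\kappa}z^*_j\sinh(ku)\frac{dk}k\Big).$$
The integral converges for $|\operatorname{Re}u|<\kappa+\delta_a$, so Lemma 4.1 gives holomorphy. The first identity in (2.1) follows from $\varphi_j(u)\varphi_j(-u)=1$.

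Put $F=\varphi_j/D$. Then
$$F'(u)/F(u)=\int_0^\infty\big(e^{-k(\kappa-u)}z_j^*-e^{-ku}z_j\big)\,dk .$$
Hence $F(\kappa-u)/F^*(u)$ is a real constant. Also $\varphi_j'/\varphi_j\to0$ as $|\operatorname{Im}u|\to\infty$, so $|\varphi_j|\to1$ and the constant is $\pm1$. By (Y4), the two sides of the second identity in (2.1) are proportional. By Lemma 4.1, their highest diagonal entries are $\pm F(\kappa-u)D^*(u)$ and $\pm F^*(u)D^*(u)$. This proves the proposition. $\Box$

We next compute the scalars in the fusion relations. By (4.1), there is a nonempty multiset $Z_a$ with $\sum_{\zeta\in Z_a}e^{-k\zeta}=\sinh(kd_a/2)\Gamma_{ar}$. Its elements are positive by (4.2). Replacing $k$ by $-k$ gives $\kappa-Z_a=Z_a^*$. Therefore $Z_a\subset(0,\kappa)$ and
$$\sinh(kd_a/2)\,G_{ar}(k)=\sum_{\zeta\in Z_a}\frac{\sinh k(\kappa-\zeta)}{\sinh k\kappa}.\tag{4.5}$$
Put
$$\sigma_a(u)=\prod_{\zeta\in Z_a}\frac{\sin(\lambda(\zeta-u)/2)}{\sin(\lambda(\zeta+u)/2)},\qquad m_a=\sum_{\zeta\in Z_a}\sin\lambda\zeta>0 .$$
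Then $|\sigma_a(u)|<1$ for $0<\operatorname{Re}u<\kappa$.

**Lemma 4.2** *Let $\rho_j(u)$ be the scalar in (Y4) for the composition factor $S_j$ in (Y5). Then*
$$\varphi_j(u+\tfrac{d_a}2)\varphi_j(u-\tfrac{d_a}2)=\sigma_a(u)^{\delta_{xl}}\varphi_{j^-}(u)\varphi_{j^+}(u)=\pm\rho_j(u)^{-1}\varphi_{S_j}(u).$$

**Proof** Direct calculation gives $(\Delta z)_j=\delta_{xl}\sinh(kd_a/2)G_{ar}$. Insert (4.5), and use (4.4) with the product formula for the sine. This gives the first equality.

By Lemma 3.1(ii), $(Mz)_j=\delta_{ar}\sum_p e^{-k\zeta_p}$, where $\zeta_p=|x-l|/2+d_a(p-\frac12)$ and $1\le p\le\min(x,l)/d_a$. By (Y4) and (Y5), $\rho_j=\prod_p(u+\zeta_p)/(u-\zeta_p)$ if $a=r$, and $\rho_j=1$ otherwise. Now apply (4.4). $\Box$

## 5 Largest eigenvalue of the transfer matrix

### 5.1 Absence of zeros

Let $\mathcal M_j(u)$ be the product of the $n$ matrices $\mathsf R_j(u)$ acting on $W_j\otimes V^{\otimes n}$. For $0\le\eta\le\kappa/2$, define an operator on $\operatorname{End}(V^{\otimes n})$ by
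$$\mathcal T_j(u)\Psi=\operatorname{tr}_{W_j}\big[\mathcal M_j(\eta+u)(1\otimes\Psi)\mathcal M_j(\eta-\bar u)^\dagger\big].$$
It is holomorphic for $|\operatorname{Re}u|<\eta+\delta_a$ and completely positive for imaginary $u$. It tends to the scalar $Q_j$ as $|\operatorname{Im}u|\to\infty$, uniformly in $\eta$.

The last factor under the trace is $\mathcal M_j(u-\eta)^{-1}$. So the construction is multiplicative on tensor products of auxiliary modules, and additive over composition factors up to the scalars of (Y4). Hence the $\mathcal T_j(u)$ commute, and Lemma 4.2 gives
$$\mathcal T_j(u+\tfrac{d_a}2)\mathcal T_j(u-\tfrac{d_a}2)=\big(\sigma_a(\eta+u)\sigma_a(\eta-u)\big)^{n\delta_{xl}}\mathcal T_{j^-}(u)\mathcal T_{j^+}(u)+\mathcal T_{S_j}(u).\tag{5.1}$$
Put $\Sigma_a=\{|\operatorname{Re}u|\le d_a/2\}$.

**Proposition 5.1** *There is a joint eigenvalue $\tau_j(u)$ such that $\tau_j(iy)$ is the spectral radius of $\mathcal T_j(iy)$ for all real $y$, and $\tau_j$ has no zeros in $\Sigma_a$.*

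**Proof** The module $V^{\otimes n}$ is simple. By (Y4), a suitable finite sum of maps $\mathcal T_{(r,l)}(iy)$ is an irreducible completely positive map. By [EH], its spectral radius is an algebraically simple eigenvalue with a positive definite eigenvector. By commutativity this is a joint eigenvector, and after normalization it depends continuously on $\eta$.

A positive map with a positive definite eigenvector has that eigenvalue as its spectral radius. This proves the first assertion. It also gives $\tau_j(-\bar u)=\overline{\tau_j(u)}$.

Fix an integer $N$, and consider the set of $\eta$ for which no $\tau_j$ of length at most $N$ vanishes in $\Sigma_a$. It contains $0$, where the eigenvector is the identity and $\tau_j=Q_j$. It is open, by the behaviour at infinity.

At a limit point of this set, Hurwitz's theorem excludes zeros in the open strips. The factors of $S_j$ have length at most $N$ and are evaluated inside their open strips, so $\tau_{S_j}(iy)>0$. The other term of (5.1) is nonnegative. Thus
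$$|\tau_j(d_a/2+iy)|^2\ge\tau_{S_j}(iy)>0,$$
and there are no zeros on the boundary either. The set is closed, so it is all of $[0,\kappa/2]$. $\Box$

From now on $\eta=\kappa/2$. By (2.1), $\mathcal T_{(r,l)}(u)$ is unitarily equivalent to $\pm T(\kappa/2+u)$. Also by (2.1), on $\operatorname{Re}u=-\kappa/2$ the operator $\mathcal T_j(u)$ is the trace over $W_j$ of a unitary operator. The map $\Psi\mapsto\Psi^\dagger$ exchanges $u$ and $-\bar u$. By the maximum principle,
$$\|\mathcal T_j(u)\|\le Q_j\qquad(|\operatorname{Re}u|\le\kappa/2).\tag{5.2}$$

The function $f_j=\log|\tau_j|$ is bounded and harmonic on $\Sigma_a$, and even in $\operatorname{Re}u$. It satisfies
$$e^{2f_j(d_a/2+iy)}=s_j(y)\,e^{f_{j^-}(iy)+f_{j^+}(iy)}+e^{f_{S_j}(iy)}.\tag{5.3}$$
Here $s_j=1$ for $x\ne l$, and
$$s_{(a,l)}(y)=\prod_{\zeta\in Z_a}\Big(\frac{\cosh\lambda y-\sin\lambda\zeta}{\cosh\lambda y+\sin\lambda\zeta}\Big)^{L/2}\le\exp(-Lm_ae^{-\lambda|y|}).\tag{5.4}$$

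### 5.2 Comparison of solutions

In the next lemma all functions are defined on the strips $\Sigma_a$, are even in $\operatorname{Re}u$, and vanish at length $0$.

**Lemma 5.2** *Let the $g_j$ be subharmonic and bounded above, and satisfy (5.3) with "$\le$" and coefficients $s_j$. Let the $\tilde g_j$ be bounded and harmonic, and satisfy (5.3) with coefficients $\tilde s_j$, where $0\le s_j\le\tilde s_j\le1$. Suppose $\sup(g_{(a,N)}-\tilde g_{(a,N)})\le o(N)$ for integers $N\to\infty$. Then $g_j\le\tilde g_j$ for all $j$.*

**Proof** Choose $h_a>0$ with $\sum_b(\alpha_a,\alpha_b)h_b>0$, and put $h_j=xh_a$. Then $h_{j^-}+h_{j^+}=2h_j$ and $h_{S_j}<2h_j$.

Let $\epsilon$ be the maximum of $\sup(g_j-\tilde g_j)/h_j$ over lengths $0<x\le N$, and suppose $\epsilon>0$. For $x<N$,
$$e^{2g_j(d_a/2+iy)}\le e^{2\epsilon h_j}\,\tilde s_je^{\tilde g_{j^-}+\tilde g_{j^+}}+e^{\epsilon h_{S_j}}e^{\tilde g_{S_j}}.$$
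Since the $\tilde g_j$ are bounded, the right side is at most a constant smaller than $1$ times $e^{2\epsilon h_j+2\tilde g_j(d_a/2+iy)}$. By the maximum principle, $\sup(g_j-\tilde g_j)<\epsilon h_j$. So $\epsilon$ is attained at length $N$. Let $N\to\infty$. $\Box$

**Corollary 5.3** *On $\Sigma_a$ we have $\log Q^a_{\max(x-l,0)}\le f_j\le\log Q^a_x$.*

**Proof** The upper bound is (5.2). At an integer length, drop the first term on the right of (5.3). This gives $\sum_b(\alpha_a,\alpha_b)\inf f_{(b,N)}\ge0$, so $f_{(a,N)}\ge0$. The constants $\log Q^a_{\max(x-l,0)}$ satisfy (5.3) with "$\le$". Apply Lemmas 5.2 and 3.2. $\Box$

### 5.3 Scaling limit

Put $y_L=\lambda^{-1}\log2L$. Then $s_{(a,l)}(y+y_L)\to\exp(-m_ae^{-\lambda y})$.

By Corollary 5.3, a subsequence of the $f_j(u+iy_L)$ converges in the open strips. By (5.3) the boundary values converge too. The limit $f^\infty$ solves (5.3) with the limiting coefficients and obeys the same bounds. By Lemma 5.2 it is unique, so the whole sequence converges. Comparing $f^\infty$ with its translates shows that it is nondecreasing in $y$.

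Its limits as $y\to\pm\infty$ are constant solutions. At $+\infty$ the limit is $\log Q_j$, by Lemma 5.2. At $-\infty$ the coefficient $s_{(a,l)}$ is zero. Since the Cartan matrix is invertible, the limit vanishes at length $l$. Below length $l$ it is therefore a family $\log\tilde Q_j$ as in §3.4. Above length $l$ it is $\log Q^a_{x-l}$, again by Lemma 5.2.

Define
$$\mu_j(y)=2f_j(\tfrac{d_a}2+iy)-f_{S_j}(iy),\qquad\nu_j(y)=2f_j(\tfrac{d_a}2+iy)-f_{j^-}(iy)-f_{j^+}(iy),$$
and define $\mu_j^\infty,\nu_j^\infty$ in the same way from $f^\infty$. We abbreviate the index $(a,l)$ to $a$. By (5.3) and Corollary 5.3,
$$0\le\mu_a(y)\le Cs_a(y),\tag{5.5}$$
with $C$ independent of $L$.

**Proposition 5.4**
$$\lambda\sum_am_a\int_{\mathbf R}e^{-\lambda y}\mu_a^\infty(y)\,dy=\frac{\pi^2c}6 .$$

**Proof** We omit the superscript $\infty$. Put $\beta_j=\nu_j-\log s_j$. Equation (5.3) says that $e^{-\mu_j}+e^{-\beta_j}=1$. Hence
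$$-\frac d{dy}\mathcal L(e^{-\mu_j})=\tfrac12(\beta_j\mu_j'-\mu_j\beta_j').$$
Integrate over $\mathbf R$ and sum over all $j$ of length less than an integer $N$.

On the left, the terms at $-\infty$ of length $x>l$ cancel the terms at $+\infty$ of length $x-l$. The remaining terms at $+\infty$ are bounded in number, and tend to zero as $N\to\infty$ by Lemma 3.2. The terms at $-\infty$ of length $l$ give $|I|\pi^2/6$. By (3.1), the left side tends to $\pi^2c/6$.

On the right, integrate the terms containing $-\log s_a=m_ae^{-\lambda y}$ by parts. There are no boundary terms, by (5.5). The result is the expression in the proposition.

It remains to show that
$$\sum_{x<N}\int(\nu_j\mu_j'-\mu_j\nu_j')\,dy\longrightarrow0 .\tag{5.6}$$
Put $F_j(y)=f_j(d_a/2+iy)$. This function is bounded and monotone, so $F_j'$ is integrable. The function $f_j(\gamma+iy)$ is the convolution of $F_j$ with the even probability measure whose Fourier transform is $\cosh(k\gamma)/\cosh(kd_a/2)$.

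Thus $\nu$ and $\mu$ are obtained from $F$ by the Fourier multipliers $\Delta$ and $M$, with a common diagonal factor on the right. By Fubini's theorem and Lemma 3.1(iii), all terms of (5.6) cancel except a bounded number involving lengths $N+O(1)$. Each of these is at most $C\|F_j\|_\infty\|F_{j'}'\|_1$. By Corollary 5.3 and Lemma 3.2, this is $O(N^{-1}\log^2N)$. $\Box$

### 5.4 Proof of Theorem 2.2

At length $l$ we can invert $M$, using Lemma 3.1(i) and (4.5). This gives
$$f_r(0)=\sum_a\int_{\mathbf R}K_a(y)\mu_a(y)\,dy,\qquad K_a(y)=\frac1{2\kappa}\sum_{\zeta\in Z_a}\frac{\sin\lambda\zeta}{\cosh\lambda y-\cos\lambda\zeta}.$$
Here $K_a(y)\sim(m_a/\kappa)e^{-\lambda|y|}$ as $|y|\to\infty$. By Lemma 5.2, $\mu_a$ is even.

Shift the integral over $y>0$ by $y_L$. The bounds (5.4) and (5.5) allow dominated convergence, and Proposition 5.4 gives
$$Lf_r(0)\longrightarrow\frac1\kappa\sum_am_a\int e^{-\lambda y}\mu_a^\infty\,dy=\frac{\pi c}6 .$$
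By Proposition 5.1, $e^{f_r(0)}$ is the spectral radius of $T(\kappa/2)$. $\Box$

## 6 Ground state energy

Assume $r^*=r$ and $|I|\ge2$, so that $\kappa>1$. Transposing in the auxiliary space, by (2.1) and (Y4), gives $T(u)^\dagger=T(\kappa-\bar u)$.

Let $\theta_j(u)$ be any joint eigenvalue of the $\mathcal T_j(u)$, and put $g_j(u)=\frac12\log|\theta_j(u)\theta_j(-\bar u)|$. Then $g_r=\log|\theta_r|$, and the corresponding eigenvalue of $H$ is
$$E=-\frac{\partial g_r}{\partial\operatorname{Re}u}(-\kappa/2).$$
By (5.1), (5.2) and Lemma 5.2, we have $g_j\le f_j$ on $\Sigma_a$. On each compact subset of $|\operatorname{Re}u|<\kappa/2$ there is an $\epsilon>0$ with
$$\theta_a(u+\tfrac{d_a}2)\theta_a(u-\tfrac{d_a}2)=\theta_{S_a}(u)+O(e^{-\epsilon L}).\tag{6.1}$$

This relation expresses the $\theta_a$ on the strips $|\operatorname{Re}u|<\rho+d_a/2$ through their values on the same strips with $\rho$ decreased by at most $\frac12\min d_b$. We call its repeated use *continuation*. It reaches $\rho=\kappa/2$, and so covers a neighbourhood of the lines $\operatorname{Re}u=\pm\kappa/2$.

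### 6.1 Linearized equations

Consider the equations
$$v_a(u+\tfrac{d_a}2)+v_a(u-\tfrac{d_a}2)=v_{S_a}(u).\tag{6.2}$$
By (4.1) and Lemma 3.1(i), a finite sum of their translates gives
$$v_a(u)+v_{a^*}(u+\kappa)=0.\tag{6.3}$$

We need an estimate. Let the $v_a$ be nonnegative, harmonic and even in $\operatorname{Re}u$ on long finite parts of the $\Sigma_a$ centred at $iy_0$. Suppose (6.2) holds there for imaginary $u$, with error at most $\epsilon$. Then on shorter parts
$$v_a\le C\,(v_r(iy_0)+\epsilon).\tag{6.4}$$
Indeed, Harnack's inequality bounds $v_r$ in the interior, and the Poisson formula bounds local integrals of its boundary values. Equation (6.2) then bounds the neighbouring $v_b$ in the interior, and we proceed along the Dynkin diagram. Finally, (6.2) bounds all boundary values, and the boundary Harnack estimate gives (6.4).

**Lemma 6.1** *Let the $v_a$ be harmonic on $\mathbf C$, even in $\operatorname{Re}u$ and nonnegative on $\Sigma_a$, and suppose they satisfy (6.2). Then, with $y=\operatorname{Im}u$,*
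$$v_r(u)=(Ae^{\lambda y}+A'e^{-\lambda y})\cos(\lambda\operatorname{Re}u).$$

**Proof** By (6.3), the $v_a$ have period $2\kappa$. By (6.4) and continuation, they grow at most exponentially. So they are finite sums of modes $e^{\pm q\lambda y}\cos(q\lambda\operatorname{Re}u)$ with $q\ge1$. The zero mode is absent because the Cartan matrix is invertible.

Fix a sign and take the largest $q$ that occurs. Let $A_a$ be its coefficients, and put $\omega=q\lambda$. Then $A_a\cos(\omega\operatorname{Re}u)\ge0$ on $\Sigma_a$. By (6.2), positivity of one $A_b$ spreads to its neighbours. So all $A_a\cos(\omega d_a/2)$ are positive, and $\omega<\pi$.

These positive numbers form a fixed vector of the irreducible nonnegative matrix
$$N(\omega)_{ab}=\sum_{W^b_l(\gamma)\text{ in }S_a}\frac{\cos\omega\gamma}{2\cos(\omega d_b/2)}.$$
Its spectral radius is thus $1$. Since $|\gamma|<d_b/2$, the spectral radius increases strictly with $\omega\in[0,\pi)$. By (4.5) and $m_a>0$, $G$ has a pole at $i\lambda$, so $N(\lambda)$ already has the eigenvalue $1$. Hence $q=1$. $\Box$

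**Proposition 6.2** *Suppose a sequence of joint eigenvalues satisfies $g_a\to0$ for all $a$, locally uniformly on $|\operatorname{Re}u|<\kappa/2$. Then*
$$E=-\lambda g_r(0)+o(|g_r(0)|+L^{-1}).$$
*The hypothesis holds for $\theta=\tau$.*

**Proof** By Theorem 2.2, (5.5) and (6.4), $f_a=O(1/L)$ on compact parts of $\Sigma_a$. By (5.2) and Vitali's theorem, the hypothesis holds for $\tau$.

By continuation, $f_a$ and $g_a$ are harmonic for large $L$ on any compact subset of $|\operatorname{Re}u|<(\kappa+d_a)/2$. They satisfy (6.2) with exponentially small error.

Put $\epsilon_L=|g_r(0)|+1/L$. Both $f_a/\epsilon_L$ and $(f_a-g_a)/\epsilon_L$ are nonnegative on $\Sigma_a$, and are bounded at $a=r$, $u=0$. By (6.4) and continuation they are locally bounded. Their subsequential limits extend to $\mathbf C$ by (6.2), and Lemma 6.1 applies to them.

So every limit of $g_r/\epsilon_L$ has the form given in Lemma 6.1. For such a function, the horizontal derivative at $-\kappa/2$ is $\lambda$ times the value at $0$. $\Box$

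### 6.2 Proof of Theorem 2.3

Applied to $\tau$, Proposition 6.2 gives $E_L\le-\lambda\pi c/6L+o(1/L)$. Now take a joint eigenvector in the lowest eigenspace of $H$. Since $g_r(0)\le f_r(0)$, the same proposition gives the opposite inequality, once we verify its hypothesis.

We first claim that
$$|\theta_r(-\kappa/2+iy)|^2=1+O\big((C|y|)^L\big).\tag{6.5}$$
The operator $T(iy)T(iy)^\dagger$ is the trace over $\operatorname{End}V$ of a product of $L$ maps $\Psi\mapsto\mathsf R(iy)(\Psi\otimes1)\mathsf R(iy)^\dagger$. Each map sends $1$ to $1$. Since $\mathsf R(0)=P$, each induces a map of size $O(|y|)$ on $\operatorname{End}V/\mathbf C1$. This proves (6.5).

Let $\Phi$ be the outer function on $|\operatorname{Re}u|<\kappa/2$ with boundary modulus $\max(1,|\theta_r|)$. Let $b_L$ be the inward derivative of $\log|\Phi|$ at $-\kappa/2$. It is the integral of $\log^+|\theta_r|$ against a kernel that is $O(y^{-2})$ near this point and decays exponentially. By (5.2) and (6.5), $b_L$ is bounded.

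For large $L$ we have $E_L\le0$. Julia's lemma, applied to $\theta_r/\Phi$, gives
$$1-|(\theta_r/\Phi)(-\kappa/2+\epsilon)|\le C(E_L+b_L)\epsilon\le Cb_L\epsilon\qquad(0<\epsilon\le\kappa/2).\tag{6.6}$$

Pass to a subsequence along which all $\theta_a$ converge in the open strip. By (6.6), the limit of $\theta_r$ is not identically zero. By (6.1), neither are the other limits. By continuation, convergence extends across the boundary lines, off a discrete set. The limits extend meromorphically to $\mathbf C$ and satisfy (6.1) without error term.

Apply (6.3) to the logarithms of their moduli. Since $g_r$ is even in $\operatorname{Re}u$, we get $|\theta_r|\to1$ almost everywhere on $\operatorname{Re}u=\pm\kappa/2$. By dominated convergence, $b_L\to0$ and $|\Phi|\to1$. Then (6.6) and the maximum principle give $g_r\to0$ throughout the open strip.

For every node $a$, the limit of $g_a$ is at most $0$ on $\Sigma_a$, because $g_a\le f_a$. If it vanishes identically for one node, (6.1) forces the limits for the neighbouring nodes to attain the value $0$ in the interior. They are subharmonic, so they vanish on their strips $\Sigma_b$, and then on $|\operatorname{Re}u|<\kappa/2$ by analyticity. Hence $g_a\to0$ for all $a$. This is the hypothesis of Proposition 6.2, and Theorem 2.3 follows. $\Box$

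## References

[A] I. Affleck, Phys. Rev. Lett. 56 (1986), 746.

[BCN] H. Blöte, J. Cardy and M. Nightingale, Phys. Rev. Lett. 56 (1986), 742.

[BR] V. Bazhanov and N. Reshetikhin, J. Phys. A 23 (1990), 1477.

[CP] V. Chari and A. Pressley, *A Guide to Quantum Groups*, Cambridge, 1994, Chapter 12.

[dV] H. de Vega, J. Phys. A 20 (1987), 6023.

[D] V. Drinfeld, Soviet Math. Dokl. 32 (1985), 254.

[DKLM] H. Duminil-Copin, K. Kozlowski, P. Lammers and I. Manolescu, arXiv:2603.06268.

[EH] D. Evans and R. Høegh-Krohn, *Spectral properties of positive maps on C\*-algebras*, J. London Math. Soc. 17 (1978).

[FGK] S. Faulmann, F. Göhmann and K. Kozlowski, arXiv:2305.06679.

[GT] S. Gautam and V. Toledano Laredo, *Yangians, quantum loop algebras, and abelian difference equations*, J. Amer. Math. Soc. 29 (2016).

[GTW] S. Gautam, V. Toledano Laredo and C. Wendlandt, *The meromorphic R-matrix of the Yangian*, Progr. Math. 340 (2021).

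[GW] S. Gautam and C. Wendlandt, *Poles of finite-dimensional representations of Yangians*, arXiv:2009.06427.

[GNW] N. Guay, H. Nakajima and C. Wendlandt, *Coproduct for Yangians of affine Kac–Moody algebras*, Adv. Math. 338 (2018).

[HKOTY] G. Hatayama, A. Kuniba, M. Okado, T. Takagi and Y. Yamada, *Remarks on fermionic formula*, Contemp. Math. 248 (1999).

[H] D. Hernandez, *The Kirillov–Reshetikhin conjecture and solutions of T-systems*, J. reine angew. Math. 596 (2006).

[HZ] D. Hernandez and H. Zhang, *Shifted Yangians and polynomial R-matrices*, arXiv:2103.10993.

[HR] L. Hilfiker and I. Runkel, *Existence and uniqueness of solutions to Y-systems and TBA equations*, arXiv:1708.00001.

[IIKKN] R. Inoue, O. Iyama, B. Keller, A. Kuniba and T. Nakanishi, *Periodicities of T and Y-systems, dilogarithm identities, and cluster algebras I, II*, Publ. RIMS 49 (2013).

[KMN] S.-J. Kang, M. Kashiwara, K. Misra, T. Miwa, T. Nakashima and A. Nakayashiki, *Affine crystals and vertex models*, Int. J. Mod. Phys. A 7, Suppl. 1A (1992).

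[KP] A. Klümper and P. Pearce, Physica A 183 (1992), 304.

[Ko] K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, arXiv:1508.05741.

[Ku] A. Kuniba, Nucl. Phys. B 389 (1993), 209.

[KNS] A. Kuniba, T. Nakanishi and J. Suzuki, *T-systems and Y-systems in integrable systems*, arXiv:1010.1344.

[Nj] H. Nakajima, *t-analogs of q-characters of Kirillov–Reshetikhin modules of quantum affine algebras*, Represent. Theory 7 (2003).

[Nk] T. Nakanishi, *Dilogarithm identities for conformal field theories and cluster algebras: simply laced case*, Nagoya Math. J. 202 (2011).

[V] D. Vogan, *Unitarizability of certain series of representations*, Ann. of Math. 120 (1984).

[Y] S. Yamane, *Perfect crystals of $U_q(G_2^{(1)})$*, J. Algebra 210 (1998).
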